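\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\A}{\mathbb A}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\sH}{\mathscr H}\newcommand{\fU}{\mathfrak U}\newcommand{\bE}{\mathbf E}
\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Trop}{Trop}\DeclareMathOperator{\trop}{trop}
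\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\val}{val}

\title[Dolbeault Cohomology of Berkovich Spaces]{Finiteness and Poincar\'e Duality for the Dolbeault Cohomology of Berkovich Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Dolbeault cohomology of a smooth proper Berkovich space of any dimension is finite dimensional and satisfies Poincar\'e duality, when it is computed with the $\delta$-forms generated by piecewise linear functions. These include the smooth forms of Chambert-Loir--Ducros and the weakly smooth forms of Gubler--Jell--Rabinoff. We make no assumption on the reduction or on the residue characteristic, and the space need not be algebraic. For good reduction the cohomology is the ring of cycles on the special fiber modulo numerical equivalence.
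\end{abstract}

\maketitle

\section{Introduction}

On a compact complex manifold of dimension $n$, the Dolbeault groups $H^{p,q}$ are finite dimensional, and integration identifies $H^{n-p,n-q}$ with the dual of $H^{p,q}$. Berkovich spaces also carry $(p,q)$-forms, and a basic problem is to find a natural class of forms for which both statements remain true. Gubler, Jell and Rabinoff \cite{GJR2} solved this problem for curves. We solve it in every dimension.

Let $K$ be a field complete for a nontrivial non-Archimedean valuation $v$, with value group $\Gamma$ and residue field $k$. We assume that \emph{$K$ is algebraically closed}; this assumption is removed in Corollary~\ref{cor:anyfield}.

\subsection{Forms on Berkovich spaces}
Chambert-Loir and Ducros \cite{CLD} defined \emph{smooth forms} by pulling back Lagerberg's forms \cite{Lag} along tropicalization maps $t_f=(v(f_1),\dots,v(f_m))$, where the $f_i$ are invertible analytic functions. Poincar\'e duality holds for Lagerberg forms on tropical manifolds \cite{JSS} and for smooth forms on Mumford curves \cite{JW}. However, Jell \cite{Jel} showed that $H^{1,1}$ of a smooth projective curve can be infinite dimensional.

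Gubler, Jell and Rabinoff allowed harmonic functions as tropical coordinates and obtained the larger sheaf of \emph{weakly smooth forms} \cite{GJR1}. They proved finiteness and duality for curves, by using semistable reduction to pass to metric graphs \cite{GJR2}. In higher dimension we know of no earlier theorem of this kind that covers all smooth proper spaces. The closest result is due to Mikami \cite{Mik}. He constructs an intersection homology with Poincar\'e duality for a fixed tropical variety, and shows that for suitable toric embeddings over a trivially valued field it computes cycles modulo numerical equivalence.

\subsection{Rational $\delta$-forms}
A function is \emph{piecewise linear} if it is locally of the form $\psi\circ t_f$, where $\psi$ is a continuous piecewise affine function with rational slopes and constant terms in $\Gamma$. These are the model functions of Arakelov theory, and harmonic functions are the real linear combinations of those with vanishing $d'd''$. We allow \emph{all} piecewise linear functions as coordinates, and keep their second derivatives as forms.

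This can be done inside the algebra of $\delta$-forms, introduced by Gubler and K\"unnemann \cite{GK} and extended by Mihatsch \cite{Mih1,Mih2}. On a smooth space $X$, call a $\delta$-form \emph{rational} if it is locally a sum of terms
\[
g(\varphi_1,\dots,\varphi_l)\;d'\varphi_I\wedge d''\varphi_J\wedge d'd''\varphi_{j_1}\wedge\dots\wedge d'd''\varphi_{j_r}
\]
with $g$ smooth and the $\varphi_j$ piecewise linear. The sheaf $\cB^{\bullet,\bullet}$ of rational $\delta$-forms is the smallest differential algebra containing the functions $g(\varphi)$. It contains the smooth forms, the weakly smooth forms, and the first Chern forms of formal metrics. We put
\[
H^{p,q}(X)=H^q\bigl(\cB^{p,\bullet}(X),d''\bigr).
\]

\subsection{Results}
Our main result is proved in Section~\ref{sec:duality}.

\begin{thmA}[Finiteness and Poincar\'e Duality]
Let $X$ be a smooth proper $K$-analytic space of pure dimension $n$. Then every $H^{p,q}(X)$ is finite dimensional, and the pairings
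\[
H^{p,q}(X)\times H^{n-p,n-q}(X)\longrightarrow\R,\qquad(\alpha,\beta)\longmapsto\int_X\alpha\wedge\beta,
\]
are perfect.
\end{thmA}

For curves these groups coincide with those of \cite{GJR2} (Corollary~\ref{cor:curves}). For totally degenerate abelian varieties they have the same dimensions as in complex geometry (Corollary~\ref{cor:tori}). At the other extreme we have the following special case of Theorem~\ref{thm:purity}.

\begin{thmB}[Good Reduction]
Suppose that $X$ has a smooth formal model with projective special fiber $Y$. Then $H^{p,q}(X)=0$ for $p\ne q$, and $H^{p,p}(X)$ is the space of real codimension $p$ cycles on $Y$ modulo numerical equivalence.
\end{thmB}

We make no claim about the cohomology of weakly smooth forms in higher dimension, or about the full sheaf of $\delta$-forms, where irrational polyhedra are allowed. We also do not assert a $d''$-Poincar\'e lemma for $\cB$. Its place is taken by Proposition~\ref{prop:stalk}.

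\subsection{Forms on fields and motives}
Semistable reduction is not available in our generality. Instead we show that the stalk of $\cB$ at $x$ depends only on the field $\sH(x)$. Up to quasi-isomorphism it is a limit of Gysin complexes of cycles modulo numerical equivalence (Sections~\ref{sec:fields} and~\ref{sec:spaces}). These limits satisfy an analogue of Milnor's exact sequence for the $K$-theory of $F(t)$. It follows that $H^{p,q}$ is a cohomology theory for rigid analytic motives (Section~\ref{sec:descent}). We compute this theory on motives of good reduction, using alterations over $k$ (Section~\ref{sec:good}). Such motives generate all others \cite{Ayo,AGV}, and so Theorem~A reduces to the fact that the intersection pairing modulo numerical equivalence is perfect.

Several ideas are borrowed. Gysin complexes go back to Deligne and Morgan \cite{Mor}, and their motivic versions to \cite{GS,GN}. Cycles on special fibers were used as non-Archimedean forms in \cite{BGS}. That blowing up makes numerical classes polynomial in divisors is also used in \cite{Mik}. Deducing finiteness and duality from representability is the method of \cite{CD1}. The case $p=0$ of our representability theorem is a form of Vezzani's Berkovich realization \cite{Vez}, and sheaves governed by completed residue fields are central to \cite{Sch}.

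\section{Differential Forms on Fields}\label{sec:fields}

In this section all fields are extensions of the algebraically closed field $k$. We attach to each of them an algebra of germs of forms, and we compute its cohomology for a rational function field.

\subsection{Divisors and numerical classes}
For $Y$ smooth and projective over $k$, let $N(Y)=\bigoplus N^r(Y)$ be the ring of cycles modulo numerical equivalence, tensored with $\R$. It is finite dimensional, and pull-back by a surjective morphism is injective.

A \emph{pair} $(Y,D)$ consists of such a $Y$ and a strict normal crossings divisor $D=\sum D_i$. The $D_i$ are smooth but may be disconnected or empty. We put $D_I=\bigcap_{i\in I}D_i$ and $D_\emptyset=Y$. A morphism $(Y',D')\to(Y,D)$ is a morphism $f\colon Y'\to Y$ with $f^{-1}(D)\subset D'$. A pair \emph{in $F$} is a connected pair with an embedding $k(Y)\subset F$.

If $F$ is algebraically closed, the pairs in $F$ form a directed system by de Jong's theorem \cite{dJ}, which we use freely. We put $N(F)=\varinjlim N(Y)$. An $F$-point of a smooth projective variety $Z$ gives a map $N(Z)\to N(F)$. On an arbitrary projective variety $Z$, it sends line bundles to classes in $N^1(F)$. A polynomial in such classes that vanishes in $N(\overline{k(Z)})$ has degree zero on all subvarieties of $Z$, by the projection formula. It therefore vanishes at every $F$-point of $Z$.

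We write $(\Omega,\nu)$ for an algebraically closed field with a valuation of any rank that is trivial on $k$. Its value group is $\Lambda_\nu$ and its residue field is $\Omega_\nu$. A \emph{valuation of $F$} is an embedding of $F$ in such a field.

A \emph{divisor of $F$} is a $\Q$-Cartier divisor $E$ on a projective model of a finitely generated subfield, up to pull-back. A valuation has a center $\Spec\Omega_\nu\to Y$ on the model $Y$. Hence $E$ has a value $\nu(E)\in\Lambda_\nu$ and a class $c_\nu(E)\in N^1(\Omega_\nu)$. The divisors form a $\Q$-vector space $\Div(F)$ closed under minima, and the principal divisors generate it under these operations. In particular, any rational conewise linear function can be applied to a tuple of divisors.

\subsection{Forms: definitions}
Let $\cA$ denote Lagerberg forms. Let $P_l=\cA(\R^l)[z_1,\dots,z_l]$, where $z_j$ has bidegree $(1,1)$. Extend $d'$ and $d''$ from functions to odd derivations of $P_l$ by
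\[
d'(d''x_j)=z_j=-d''(d'x_j),\qquad d'(d'x_j)=d''(d''x_j)=d'z_j=d''z_j=0 .
\]
This differential algebra is functorial for affine maps.

The field of Hahn series $\Omega((\epsilon^\R))$ is algebraically closed. For a series with leading term $a\epsilon^r$, put $\ord=r$ and $\nu^*=(r,\nu(a))\in\R\times\Lambda_\nu$. With the lexicographic order, $\nu^*$ is a valuation with residue field $\Omega_\nu$. A \emph{Hahn point} of a $k$-scheme is a point with values in such a field. A \emph{test} of $F$ is a Hahn point of $\Spec F$. Valuations of $F$ are the tests with constant image.

Let $\alpha\in P_l$ and $E\in\Div(F)^l$. At a test, write $\nu^*(E_j)=(\ord E_j,\lambda_j)$. The \emph{value} of $\alpha(E)$ is the element of
\[
\textstyle\bigwedge(\Lambda_{\nu,\R}\oplus\Lambda_{\nu,\R})\otimes N(\Omega_\nu)
\]
obtained by the substitution
\[
x_j\mapsto\ord E_j,\qquad d'x_j\mapsto(\lambda_j,0),\qquad d''x_j\mapsto(0,\lambda_j),\qquad z_j\mapsto c_{\nu^*}(E_j).
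\]

\begin{defn}
Let $F$ be algebraically closed. We declare $\alpha(E)=0$ if there is a finite set $S\subset F^\times$ such that its value is zero at all tests with $|\ord f|<1$ for $f\in S$. The resulting algebra of expressions $\alpha(E)$ is $B(F)$.

For a subspace $V\subset\Div(F)$, let $B[V]$ consist of the $\alpha(E)$ with $E\in V^l$. Let $C[V]\subset B[V]$ consist of those for which $\alpha$ is a polynomial in the $d'x_j$ and $z_j$ with constant coefficients. For an arbitrary field $F$, put $B(F)=B[\Div F]$ and $C(F)=C[\Div F]$ inside $B(\overline F)$.
\end{defn}

An element of $C(F)$ is zero if and only if its values at all valuations are zero.

Let $F$ be algebraically closed, let $(Y,D)$ be a pair in $F$ with $D=D_1+\dots+D_N$, and let $t_1,\dots,t_s\in F$ be algebraically independent over $k(Y)$. Let $V$ be the span of the $\dv t_j$ and the $D_i$. A tuple $E\in V^l$ is given by a linear map $\ell\colon\R^{s+N}\to\R^l$. Put $\sigma_I=\R^s\times\R_{\ge0}^I$. Restricting $\ell^*\alpha$ to $\sigma_I$, and replacing the variables $z$ by the classes of the corresponding divisors, gives
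\[
\alpha_I\in\cA(\sigma_I)\otimes N(D_I).
\]

\begin{lem}\label{lem:criterion}
The following are equivalent.
\begin{enumerate}
\item $\alpha(E)=0$ in $B(F)$.
\item Every $\alpha_I$ vanishes near the origin.
\item For some $\eta>0$, the value of $\alpha(E)$ is zero at all Hahn points of $(Y\setminus D)\times\Gm^s$ with $|\ord E|<\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
At a Hahn point let $I=\{i:\nu^*(D_i)>0\}$. The center lies in $D_I$, and the value is obtained from $\alpha_I$ at the point $\ord(\dv t,D)\in\sigma_I$. The form $\alpha_I$ is pulled back from the cone $\ell(\sigma_I)$, and $\sigma_I\to\ell(\sigma_I)$ is open at the origin. So (2) implies (3). Clearly (3) implies (1).

Assume (1). Let $Z$ be a component of $D_I$, and write $\widehat{\mathcal O}_{Y,Z}=k(Z)[[y_i]]_{i\in I}$ with $y_i$ an equation of $D_i$. For $u$ in the interior of $\sigma_I$, send each of the variables $t_j,y_i$ to $T_a\epsilon^{u_a}$, where $a$ is its index and the $T_a$ are indeterminates. Extend this to a test of $F$, sending a transcendence basis over $k(Y)(t)$ to further indeterminates. Choose $\nu$ trivial on $k(Z)$ with the $\nu(T_a)$ linearly independent.

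For each $f\in F^\times$ we have $|\ord f|\le C_f|u|$. This is clear for polynomials and follows in general from Newton polygons. So the value vanishes for small $u$. The $\nu(T_a)$ are independent and $N(Z)\to N(\Omega_\nu)$ is injective, so $\alpha_I(u)$ vanishes on $Z$. This proves (2).
\end{proof}

Any finite set of divisors lies in some $V$ as above. Hence $B(F)\to B(F')$ is injective for every field extension.

\begin{prop}\label{prop:differential}
The differentials of the $P_l$ induce differentials $d',d''$ on $B(F)$. For $V$ as above, $C[V]\to B[V]$ is a quasi-isomorphism for $d''$, and
\[
\textstyle C[V]=\bigwedge(d'\dv t_1,\dots,d'\dv t_s)\otimes C[\operatorname{span}(D_i)] .
\]
\end{prop}

\begin{proof}
Let $\cA_I$ be the space of germs at $0$ of Lagerberg forms on $\sigma_I$. Let $\cA_I^\circ$ consist of those restricting to zero on each $\sigma_{I\setminus i}$. Coordinate projections and inclusion--exclusion give $\cA_J=\bigoplus_{I\subset J}\cA_I^\circ$. Let $\mathfrak a_I$ be the kernel of $\R[z]\to N(D_I)$. These ideals increase with $I$, so Lemma~\ref{lem:criterion} gives
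\[
B[V]=\bigoplus_I\cA_I^\circ\otimes\R[z]/\mathfrak a_I .
\]
For $\beta\in\cA_I^\circ$ and $c\in\R[z]$ we have
\[
d''(\beta c)=(d''_L\beta)c-\sum_a(\iota_a\beta)z_ac ,
\]
where $d''_L$ is Lagerberg's differential and $\iota_a$ is the contraction removing $d'x_a$. If $a$ is the index of some $t_j$, then $\iota_a\beta\in\cA_I^\circ$ and $z_a\in\mathfrak a_I$. If $a$ is the index of $i\in I$, then $\iota_a\beta\in\cA_I^\circ\oplus\cA_{I\setminus i}^\circ$, and $z_a\mathfrak a_I\subset\mathfrak a_{I\setminus i}$ by the projection formula. So $d''$ is well defined, and so is $d'$ by symmetry.

Filter by the degree in $z$. The graded differential is $d''_L$. By the ordinary Poincar\'e lemma, the $d''_L$-cohomology of $\cA_I$ is the exterior algebra on the $d'x_a$. The cohomology of $\cA_I^\circ$ is therefore spanned by the monomials divisible by $d'x_I$. These monomials, tensored with $\R[z]/\mathfrak a_I$, make up $C[V]$.
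\end{proof}

\subsection{Galois descent}

\begin{lem}\label{lem:galois}
Let a finite group $G$ act on $F$. Let $V_0\subset\Div(F)$ be a $G$-stable subspace closed under minima, and let $V_1$ be a subspace of $\Div(F)^G$. Then $B[V_0+V_1]^G=B[V_0^G+V_1]$, and likewise for $C$.
\end{lem}

\begin{proof}
We show that the average of $\alpha(E',E)$ lies in the right side, where $E'\in V_1^a$ and $E\in V_0^m$. We may assume that $G$ permutes the entries of $E$. Choose a complete rational simplicial fan in $\R^m$ on which the permutation action is \emph{regular}: if rays $\rho_i$ span a cone and so do translates $g_i\rho_i$, then there is a single $g$ with $g\rho_i=g_i\rho_i$ for all $i$. The second barycentric subdivision of the fan of orthants will do \cite[III.1]{Bre}.

Choose rational generators of the rays equivariantly, and let $X_\rho\in V_0$ be the barycentric coordinates of $E$. Then $E$ is linear in the $X_\rho$. By inclusion--exclusion our element is a sum of terms $\beta_I(E',X_I)$, indexed by sets $I$ of rays. Here $\beta_I$ vanishes when the four variables $x_\rho,d'x_\rho,d''x_\rho,z_\rho$ of any one $\rho\in I$ are set to zero.

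Such a term is zero if $I$ does not span a cone. Indeed, the effective divisors $X_\rho$, $\rho\in I$, then have no common point on a model. At a test, the center lies on those with $\nu^*(X_\rho)>0$. The value is divisible by the product of the classes of the remaining ones, and this product vanishes on the closure of the center.

Suppose that $I$ spans a cone, with stabilizer $G_I$. Let $\overline X_\rho\in V_0^G$ be the sum of the $X_{\rho'}$ over the orbit of $\rho$. Decompose $\beta_I(E',\overline X_I)$ in the same way. By regularity the only surviving terms are indexed by the cones $gI$. Thus $\beta_I(E',\overline X_I)=\sum_{g\in G/G_I}\beta_I(E',X_{gI})$, which is a multiple of the average. All of these operations preserve $C$.
\end{proof}

We have $\Div(F)^G=\Div(F^G)$. Indeed, by Gauss's lemma $\sum_g\min_i\dv(gf_i)$ is the minimum of the divisors of the coefficients of $\prod_g\sum_iT_i\,gf_i$. Purely inseparable extensions do not change $\Div$. Hence
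\begin{equation}\label{eq:invariants}
C(F)=C(\overline F)^{\operatorname{Aut}(\overline F/F)} .
\end{equation}

\subsection{Gysin complexes}
For a pair $(Y,D)$ let
\[
C(Y,D)=\bigoplus_IN(D_I)\,e_I ,
\]
where $e_I$ is the ordered product of anticommuting symbols $e_i$ of bidegree $(1,0)$, and $N^r$ has bidegree $(r,r)$. Classes are multiplied after restriction. The differential is
\[
d(ce_I)=\sum_a(-1)^a(\iota_{i_a*}c)\,e_{I\setminus i_a},\qquad I=\{i_1<i_2<\cdots\},
\]
where $\iota_{i}$ is the inclusion of $D_I$ in $D_{I\setminus i}$. For a morphism of pairs with $f^*D_i=\sum m_{ij}D'_j$, put
\[
f^*(ce_I)=\sum_{|J|=|I|}\det(m_{IJ})\,c|_{D'_J}\,e'_J .
\]
This makes sense because $D'_J$ maps to $D_I$ whenever the determinant is nonzero.

\begin{lem}[cf.\ \cite{GN}]\label{lem:pullback}
The map $f^*$ commutes with $d$.
\end{lem}

\begin{proof}
Fix $J$ with $|J|=|I|-1$ and a component $Z$ of $D'_J$. For $i=i_a$ put $\lambda_i=(-1)^{a}\det(m_{I\setminus i,J})$, and put $\mu_j=\sum_i\lambda_im_{ij}$. By Laplace expansion $\mu_j=0$ for $j\in J$, and the identity to be proved on $Z$ is
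\[
\sum_{i\in I}\lambda_i\,(\iota_{i*}c)|_Z=\sum_{j\notin J}\mu_j\,\iota_{j*}(c|_{Z\cap D'_j}).
\]
If $Z$ maps to $D_I$, both sides equal $c\cdot\sum\lambda_if^*[D_i]$. Otherwise $Z$ does not map to some $D_i$, and only this $\lambda_i$ can be nonzero. The identity is then the compatibility of direct image from $D_I$ with the refined pull-back along $Z\to D_{I\setminus i}$ \cite[6.2, 6.6]{Ful}.
\end{proof}

At a point of $(Y\setminus D)(\Omega)$, define the value of $ce_I$ to be $\bigwedge_{i\in I}(\nu(D_i),0)$ times the pull-back of $c$ by the center. It is zero unless the center lies in $D_I$. Values are compatible with products and with $f^*$.

\begin{prop}\label{prop:gysin}
For a pair in $F$, taking values identifies $C(Y,D)$ with a differential subalgebra of $(C(F),d'')$. We have $e_i=d'D_i$ and $[D_i]=d'd''D_i$. If $F$ is algebraically closed, then $C(F)$ is the union of these subalgebras.
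\end{prop}

\begin{proof}
The valuations used in Lemma~\ref{lem:criterion} show that an element is determined by its values. By \eqref{eq:invariants} we may assume $F$ algebraically closed. After blowing up strata, we may use only pairs whose strata $D_I$ are connected.

The space $N(D_I)$ is spanned by the components of Chern characters of globally generated bundles. Fix such a bundle $\mathcal V$, classified by $g_0\colon D_I\to\mathrm{Gr}$. We claim that $\ch(\mathcal V)e'_J\in C(F)$ whenever $(Y',D')$ is a pair in $F$ over $(Y,D)$ and $D'_J$ maps to $D_I$. We use induction on the dimension of the image $Z$ of $D'_J$.

Choose a rational map $g\colon Y\dashrightarrow\mathrm{Gr}$ that is regular at the generic point of $Z$ and agrees with $g_0$ there. Choose $(Y'',D'')$ over $(Y',D')$ on which $g$ is a morphism, and on which the pull-back $\mathcal V''$ of the universal bundle is an iterated extension of line bundles. Then $\ch(\mathcal V'')\in C(F)$. The difference $(\ch\mathcal V-\ch\mathcal V'')e'_J$ is a linear combination of terms $(\ch\mathcal V-\ch\mathcal V'')e''_{J''}$ with $D''_{J''}$ mapping to $Z$. If $D''_{J''}$ dominates $Z$, the two maps to $\mathrm{Gr}$ agree on it and the term is zero. The other terms lie in $C(F)$ by induction. This proves the claim.

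Thus after pull-back every element of $C(Y,D)$ is a polynomial in the $e_i$ and $[D_i]$. Conversely, every element of $C(F)$ is such a polynomial on some pair. On these polynomials $d=d''$, and Lemma~\ref{lem:pullback} finishes the proof.
\end{proof}

For $D=D'+Z$ there is an exact sequence of complexes
\begin{equation}\label{eq:residue}
0\to C(Y,D')\to C(Y,D)\to C(Z,D'|_Z)\,e_Z\to0 .
\end{equation}
Together with the projective bundle formula, it shows that
\begin{equation}\label{eq:line}
C(Y,D)\longrightarrow C(Y\times\PP^1,\;D\times\PP^1+Y\times\infty)
\end{equation}
is a quasi-isomorphism.

\begin{lem}\label{lem:blowup}
Let $f\colon Y'\to Y$ be the blow-up of a union $Z$ of components of $D_1\cap D_2$, and let $D'=f^{-1}(D)$. Then $C(Y,D)\to C(Y',D')$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
By \eqref{eq:residue} and induction on the number of components, we may assume $D=D_1+D_2$. Let $p\colon E\to Z$ be the exceptional divisor, with symbol $e_0$. The map $f^*$ is injective, and its cokernel is
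\[
N(Z)\,e'_1e_0\longrightarrow N(E)\,e_0\longrightarrow N(Y')/f^*N(Y).
\]
In this cokernel $c\,e'_1=-c|_E\,e_0$ for $c\in N(D_1)$. So the first arrow is, up to sign, $c\mapsto p^*c\cdot([D'_1]+[D_2])$. The class $[D'_1]+[D_2]=[D_1]+[D_2]-[E]$ is the first Chern class of the excess bundle. The second arrow is direct image, up to sign. The complex is therefore acyclic by the blow-up formula \cite[6.7(e)]{Ful}, which is split by correspondences and so holds modulo numerical equivalence.
\end{proof}

\subsection{Rational function fields}
The next result replaces the computation on graphs in \cite{GJR2}.

\begin{prop}\label{prop:milnor}
If $F$ is algebraically closed, then
\[
C(F)\oplus\bigoplus_{a\in F}C(F)\,d'\dv(t-a)\longrightarrow C(F(t))
\]
is a quasi-isomorphism.
\end{prop}

\begin{proof}
Fix finitely many divisors of $F$ and of $F(t)$. They are obtained by linear combinations and minima from finitely many $\dv c$ with $c\in F^\times$, and from the $\dv(t-a)$ with $a$ in a finite set $A\subset F$. We may enlarge $A$ at will. We will find a pair $(S,\Delta)$ in $F$ and a pair $(Y,D)$ in $F(t)$ that support the given divisors, such that
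\begin{equation}\label{eq:finite}
C(S,\Delta)\oplus\bigoplus_{a\in A}C(S,\Delta)\,d'\dv(t-a)\longrightarrow C(Y,D)
\end{equation}
is a quasi-isomorphism. By Proposition~\ref{prop:gysin} this suffices.

Choose $(S,\Delta)$ supporting the $\dv c$ and the given divisors of $F$, such that each $a\in A\cup\{\infty\}$ defines a section $s_a$ of $Y=S\times\PP^1\to S$. We also require that the divisors $\Delta_{ab}=s_a^*(s_b)$ be supported on $\Delta$, and that for fixed $a$ they be totally ordered near each point. Let $D^v$ be the inverse image of $\Delta$ in $Y$.

We separate the sections by blow-ups which preserve these conditions. Since $Y\to S$ is smooth along any section, each $D^v+s_a$ has strict normal crossings. If the sections are not disjoint, choose $a$ and an irreducible component $\Delta_l$ of $\Delta$ such that
\[
A'=\{a\}\cup\{b:\Delta_l\subset\Delta_{ab}\}
\]
is as large as possible. Put $Z=s_a(\Delta_l)$. No $s_b$ with $b\notin A'$ meets $Z$. Otherwise, near a point of $\Delta_l\cap\Delta_{ab}$, the total order would give $\Delta_{ab}\le\Delta_{ab'}$ for all $b'\in A'\setminus\{a\}$. A component of $\Delta_{ab}$ through that point would then give a larger set.

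Blow up $Z$. The sections lift, $\Delta_{bb'}$ decreases by $\Delta_l$ for $b,b'\in A'$, and the other $\Delta_{bb'}$ are unchanged. So the conditions persist and the process terminates. At each step the cohomology of $C(Y,D^v+s_a)$ is unchanged, by Lemma~\ref{lem:blowup}. By \eqref{eq:residue}, so is that of $C(Y,D^v)$.

At the end, $D=D^v+s_\infty+\sum_{a\in A}s_a$ has strict normal crossings. By \eqref{eq:residue} and \eqref{eq:line}, the map $C(S,\Delta)\to C(Y,D^v+s_\infty)$ is a quasi-isomorphism. The quotient of $C(Y,D)$ by $C(Y,D^v+s_\infty)$ is $\bigoplus_{a\in A}C(S,\Delta)e_a$, and $d'\dv(t-a)$ maps to $e_a$. Hence \eqref{eq:finite} is a quasi-isomorphism.

Finally, blow-ups of strata of codimension two make any two divisors supported on $D$ locally comparable \cite{Gow}. After such blow-ups all the given divisors are supported on $D$. By Lemma~\ref{lem:blowup}, \eqref{eq:finite} remains a quasi-isomorphism.
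\end{proof}

\section{Differential Forms on Berkovich Spaces}\label{sec:spaces}

We now construct a sheaf whose stalks are algebras of the kind just studied, and we identify it with the sheaf of rational $\delta$-forms. A \emph{space} is a good separated analytic space over a complete extension of $K$. It may have a boundary.

\subsection{Forms on valued fields}
Fix a homomorphic section $\gamma\mapsto\varpi^\gamma$ of $v\colon K^\times\to\Gamma$. Let $L/K$ be a real valued extension, with value group $\Gamma_L$ and residue field $F_L$. Consider the quotient of the graded ring $\bigoplus_rL^{\ge r}/L^{>r}$ by the relations $\varpi^\gamma=1$. It is a twisted group algebra over $F_L$ of the torsion-free group $\Gamma_L/\Gamma$, hence a domain. Let $\mathbb F(L)$ be its fraction field. Each $f\in L^\times$ has an image $\tilde f\in\mathbb F(L)^\times$.

Let $V(L)\subset\Div(\mathbb F(L))$ be spanned by $\Div(F_L)$ and the $\dv\tilde f$. We put $B_L=B[V(L)]$ and $C_L=C[V(L)]$. These do not change under completion of $L$.

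\begin{prop}\label{prop:stalk}
Let $L$ be complete. Then $B_L$ and $C_L$ are the Galois invariants of $B_{\overline L}$ and $C_{\overline L}$, and $C_L\to B_L$ is a quasi-isomorphism for $d''$. If the $v(t_j)$ form a basis of $(\Gamma_L/\Gamma)_\Q$, then
\[
\textstyle C_L=\bigwedge(d'\dv\tilde t_j)\otimes C(F_L).
\]
\end{prop}

\begin{proof}
The $\tilde t_j$ are algebraically independent over $F_L$. For $L'/L$ algebraic, $V(L')$ is spanned by $\Div(F_{L'})$ and the $\dv\tilde t_j$. If $L'/L$ is Galois, then $F_{L'}/F_L$ is normal and the Galois group surjects onto its automorphism group. So Lemma~\ref{lem:galois} gives the first assertion. The others hold over $\overline L$ by Proposition~\ref{prop:differential}. They descend because taking invariants is exact on discrete real representations of a profinite group.
\end{proof}

\subsection{The sheaf of forms}
Let $f=(f_1,\dots,f_m)$ be units on an open subset of a space $X$. Let $\psi\colon\R^m\to\R^l$ be piecewise affine with rational slopes and constant terms in $\Gamma$, and put $\varphi=\psi\circ t_f$. For $w\in\R^m$, let $\psi_w$ be the conewise linear map with $\psi(w+u)=\psi(w)+\psi_w(u)$ for small $u$. For $\alpha\in P_l$ and a point $x$ with $t_f(x)=w$, put
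\[
\alpha(\varphi)_x=\alpha(\varphi(x)+\,\cdot\,)\bigl(\psi_w(\dv\tilde f(x))\bigr)\in B_{\sH(x)} .
\]
The divisors here lie in $V(\sH(x))$. Indeed, $\psi$ is a difference of minima of affine functions, and the ratio of two monomials of the same valuation has its image in $F_{\sH(x)}$. Every element of $B_{\sH(x)}$ arises in this way, since $\mathcal O_{X,x}$ has dense image in $\sH(x)$.

\begin{defn}
A section of $\cB_X$ is a family of elements $\omega_x\in B_{\sH(x)}$ that is locally of the form $\alpha(\varphi)$.
\end{defn}

This is a sheaf of bigraded differential algebras, with pull-back along all morphisms. To find its stalks, let $W_x\subset\mathbb G_{m,k}^m$ be the Zariski closure of the point $\tilde f(x)$.

We use two facts about the initial degenerations $\ini_uW$ of a subvariety $W$ of a torus over $k$ \cite[\S\S2.4--2.6 and Proposition 3.2.11]{MS}. First, $\ini_{u'}\ini_uW=\ini_{u+u'}W$ for $u'$ small. Second, the leading terms $(p_j\epsilon^{u_j})_j$ of the Hahn points of $W$ are exactly those with $p\in(\ini_uW)(\Omega)$.

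\begin{lem}\label{lem:spread}
For $y$ near $x$ we have $W_y\subset\ini_uW_x$, where $u=t_f(y)-t_f(x)$.
\end{lem}

\begin{proof}
Put $w=t_f(x)$. The ideal of $W_x$ is homogeneous for the grading $a\mapsto\langle a,w\rangle\in\R/\Gamma$. So it has a finite universal Gr\"obner basis consisting of polynomials $Q=\sum c_aT^a$ with all $\langle a,w\rangle\in\Gamma$. Lift the $c_a$ to units $c_a^\sharp$ of $K^\circ$, and put $Q^\sharp=\sum c_a^\sharp\varpi^{-\langle a,w\rangle}f^a$. At $x$, the valuation of $Q^\sharp$ exceeds the minimum of the valuations of its terms. This is an open condition, and at $y$ it says that $\ini_u(Q)$ vanishes at $\tilde f(y)$.
\end{proof}

For $w\in\R^m$ and $p\in(\Omega^\times)^m$, let $\val(w,p,\nu)$ be the value at $\nu$ of $\alpha(\psi(w)+\,\cdot\,)(\psi_w(\dv p))$. Suppose that $t_f(x)=w$ and that a test sends $\tilde f(x)$ to a point with leading terms $p\epsilon^u$, with $u$ small. Then the value of $\alpha(\varphi)_x$ at this test is $\val(w+u,p,\nu)$.

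\begin{prop}\label{prop:sheaf}
The stalk of $\cB_X$ at $x$ is $B_{\sH(x)}$.
\end{prop}

\begin{proof}
Assume $\alpha(\varphi)_x=0$. We must show that $\alpha(\varphi)_y=0$ for $y$ near $x$. Choose a pair $(Y,D)$ supporting $\psi_w(\dv\tilde f(x))$, such that $Y\setminus D\to W_x$ is an alteration. Every Hahn point of $W_x$ lifts to $Y\setminus D$. By Lemma~\ref{lem:criterion}(3) there is therefore an $\eta>0$ such that
\[
\val(w+u,p,\nu)=0\qquad\text{for all }|u|<\eta\text{ and }p\in(\ini_uW_x)(\Omega).
\]
Let $y$ be near $x$, with $t_f(y)=w+u$. A test at $y$ gives leading terms $p\epsilon^{u'}$ with $p\in\ini_{u'}W_y$. For $u'$ small, Lemma~\ref{lem:spread} gives $\ini_{u'}W_y\subset\ini_{u+u'}W_x$. So the value $\val(w+u+u',p,\nu)$ is zero.
\end{proof}

It follows that $\cB_X$ restricts to $\cB_Z$ if $Z$ is an analytic domain of $X$ or a fiber of a morphism. The usual cutoff functions \cite[\S3.3]{CLD} are sections of $\cB^{0,0}$. Hence on a compact space all $\cB^{0,0}$-modules are soft. By Proposition~\ref{prop:stalk}, the complex $\cB^{0,\bullet}$ resolves the constant sheaf $\R$. We define $H^{p,q}(X)=H^q(\cB^{p,\bullet}(X),d'')$ for every space $X$.

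\subsection{Relationship to $\delta$-forms}
We recall what we need from \cite{Mih1,Mih2}. The $\delta$-forms on $\R^m$ are a differential algebra of polyhedral currents containing the piecewise smooth forms and the tropical cycles. The product extends the tropical intersection product, and multiplication by $d'd''\psi$ is the corner locus of $\psi$. In particular $\alpha(\psi)$ is a $\delta$-form on $\R^m$.

On a space of pure dimension without boundary, units $f$ and a $\delta$-form $\gamma$ on $\R^m$ define a $\delta$-form $t_f^\star\gamma$. This is compatible with products and differentials. The form $t_f^\star\gamma$ is determined by the products $\gamma\wedge\delta_T$, where $T$ runs through the tropical varieties of local refinements of $f$. Compactly supported $\delta$-forms of top degree can be integrated, and Stokes' formula holds. Weakly smooth forms are $\delta$-forms.

\begin{prop}\label{prop:delta}
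Let $X$ be smooth over $K$. The rule $\alpha(\psi\circ t_f)\mapsto t_f^\star(\alpha(\psi))$ identifies $\cB_X$ with the sheaf of rational $\delta$-forms.
\end{prop}

\begin{proof}
We must show that the two sides vanish on the same open sets. Locally $X$ is \'etale over an affine space, so it is locally an open subset of an algebraic variety, by \cite[3.4.1]{Ber} and Krasner's lemma. Units may be replaced by close algebraic approximations. It is thus enough to use algebraic charts $\trop^{-1}(O)\subset X$, where $U\subset\Gm^m$ is a closed subvariety whose coordinates include $f$, and $O\subset\R^m$ is open. Such charts form a basis of the topology \cite{Gub}.

Choose a $\Gamma$-rational polyhedral structure on $\Trop U$ such that $\psi$ is affine on each cell $\sigma$, and $\ini_wU=\ini_\sigma U$ is constant for $w$ in the relative interior $\sigma^\circ$. Then $\ini_\sigma U$ is invariant under the subtorus $T_\sigma$ parallel to $\sigma$. Let $Z$ be an irreducible component of $\ini_\sigma U/T_\sigma$. After subtracting an affine function, each $\psi_j$ near $\sigma^\circ$ is conewise linear in the directions transverse to $\sigma$, so it defines a divisor of $k(Z)$. Replacing $z_j$ by the class of this divisor gives
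\[
\alpha_{\sigma,Z}\in\cA(\sigma)\otimes N(\overline{k(Z)}).
\]

We first claim that $\alpha(\varphi)=0$ on $\trop^{-1}(O)$ if and only if all $\alpha_{\sigma,Z}$ vanish on $\sigma^\circ\cap O$. Let $w\in\sigma^\circ\cap O$ be $\Gamma$-rational. The reduction map $\trop^{-1}(w)\to\ini_wU$ is surjective, so there is a point $x$ over $w$ with $W_x\cong T_\sigma\times Z$. Take the lexicographic valuation in the coordinates of $T_\sigma$, trivial on $k(Z)$. The value of $\alpha(\varphi)_x$ there is $\alpha_{\sigma,Z}(w)$. This gives one implication, since such $w$ are dense.

Conversely, the values to be considered are the $\val(w,p,\nu)$ with $w\in O$ and $p\in(\ini_wU)(\Omega)$. Let $\sigma$ be the cell whose relative interior is entered by moving from $w$ infinitesimally in the direction $\nu(p)$. Modulo $T_\sigma$, the point $p$ reduces to a point of some $Z$. The value is the pull-back of $\alpha_{\sigma,Z}(w)$ to this point, so it vanishes if $\alpha_{\sigma,Z}(w)$ does. This proves the claim.

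Near $w\in\sigma^\circ$, the cycle $\Trop U$ is a translate of $\sum_Zm_Z\Trop(T_\sigma\times Z)$ with $m_Z>0$ \cite[\S\S3.3--3.4]{MS}. Iterated corner loci on $\Trop Z$ compute intersection numbers of the corresponding divisors \cite{FS,Kat}. Therefore the coefficient of $\alpha(\psi)\wedge\delta_{\Trop U}$ along $\sigma$ is
\begin{equation}\label{eq:coefficient}
\sum_Zm_Z\deg_Z\alpha_{\sigma,Z}.
\end{equation}
Hence $\alpha(\varphi)=0$ implies $t_f^\star(\alpha(\psi))=0$.

Now suppose that $\alpha_{\sigma,Z}(w)\ne0$ at a $\Gamma$-rational $w\in\sigma^\circ\cap O$. Then it has nonzero degree on a subvariety $Z_0$ of a projective model of $Z$. If $Z_0$ is a proper subvariety, a nonzero multiple of it is the direct image of a power of the exceptional divisor of its blow-up \cite[4.3]{Ful}. So there are divisors $E_1,\dots,E_r$ of $k(Z)$, with $r\ge0$, such that
\[
\deg_Z\bigl(\alpha_{\sigma,Z}(w)\,[E_1]\cdots[E_r]\bigr)\neq0 .
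\]
Write $E_i=\psi'_i(\dv h)$, where $h$ is a tuple of Laurent polynomials on $\Gm^m/T_\sigma$ that are nonzero on $Z$. Include one that vanishes on all the other components. Lift $h$ to functions of valuation $\ge0$ on $\trop^{-1}(w)$, and add these to the chart, obtaining $U'$. The initial degeneration of $U'$ at $(w,0)$ is, as a set, the graph of $h$ over a dense open subset of $T_\sigma\times Z$. By \eqref{eq:coefficient}, the current $\alpha(\psi)\wedge\bigwedge_id'd''\psi'_i\wedge\delta_{\Trop U'}$ is nonzero near $(w,0)$. So $t_f^\star(\alpha(\psi))\neq0$.
\end{proof}

\section{Descent and Homotopy Invariance}\label{sec:descent}

In this section we verify the properties that make $H^{p,q}$ a cohomology theory for motives.

\subsection{Descent}

\begin{lem}\label{lem:descent}
\begin{enumerate}
\item Let $X$ be a compact space over $L$, and let $X'$ be its base change to the completion of $\overline L$. The Galois group acts on $\cB(X')$ with open stabilizers, and the invariants are $\cB(X)$.
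\item The presheaf $\cB^{p,q}$ has exact augmented \v Cech complex for any finite cover of a compact space by compact analytic domains, and for any \'etale cover of a strictly affinoid space by finitely many affinoids.
\end{enumerate}
\end{lem}

In (2), \'etale is meant in the sense of rigid geometry.

\begin{proof}
A form on $X'$ has finitely many local presentations, and these can be chosen over a finite extension of $L$. So its stabilizer is open. By Proposition~\ref{prop:stalk}, the germs of an invariant form come from $X$. The form then agrees with a pull-back near one point of a given fiber of $X'\to X$, hence near the whole fiber. This proves (1).

In (2), the \v Cech complex consists of the global sections of a complex of soft sheaves on the base, so we may check exactness at a point $x$. The fiber over $x$ is the spectrum of a nonzero finite \'etale algebra over $L=\sH(x)$. Let $S$ be its set of geometric points. By Proposition~\ref{prop:stalk}, the stalk complex consists of the Galois invariants of the exact complex $B_{\overline L}\to\operatorname{Map}(S^{\bullet+1},B_{\overline L})$.
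\end{proof}

\subsection{Discs and circles}
Let $\mathbb D=\{v(t)\ge0\}$, and let $\mathbb U_r=\{v(t)=r\}$ for $r\in\R$.

\begin{prop}\label{prop:homotopy}
For a compact space $S$, the maps
\[
\cB(S)\to\cB(S\times\mathbb D),\qquad \cB(S)\oplus\cB(S)\,d'v(t)\to\cB(S\times\mathbb U_r)
\]
are quasi-isomorphisms for $d''$.
\end{prop}

\begin{proof}
Both maps come from maps of complexes of soft sheaves on $S$. Passing to stalks, we may assume that $S$ is the spectrum of a complete field $L$. By Lemma~\ref{lem:descent}(1), we may assume $L$ algebraically closed. Let $A$ be the disc or the circle over $L$.

Let $\mathcal G\subset\cB_A^{1,0}$ be the sheaf spanned by the closed forms $d'v(f)$ with $f$ a unit. Let $G_0$ be the constant subsheaf coming from $f\in L^\times$, and put $\mathcal M=\mathcal G/G_0$. Define a complex of sheaves
\[
\mathcal P=(C_L\oplus C_L\otimes\mathcal G)\big/\bigl\langle(cg,-c\otimes g):c\in C_L,\ g\in G_0\bigr\rangle .
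\]
There is an exact sequence $0\to C_L\to\mathcal P\to C_L\otimes\mathcal M\to0$, and multiplication gives a map $\mathcal P\to\cB_A$.

This map is a quasi-isomorphism. By Proposition~\ref{prop:stalk}, it suffices to compare $\mathcal P_y$ with $C_{\sH(y)}$. At points of type 1 or 4 we have $\mathcal M_y=0$, and both equal $C_L$. At points of type 3 we have $\mathcal M_y=\R$, and both are obtained from $C_L$ by adding one exterior generator. At points of type 2 the value group is $\Gamma_L$ and the residue field is $F_L(\tau)$. There $\mathcal M_y$ has the basis $d'\dv(\tau-a)$, $a\in F_L$, and we apply Proposition~\ref{prop:milnor}.

The same description of the stalks identifies $\mathcal M$ with $\mathcal H/\R$, where $\mathcal H$ is the restriction to $A$ of the sheaf of harmonic functions on the affine line over $L$ \cite{Thu}. The Laplacian resolves $\mathcal H$ by two soft sheaves: the functions that are piecewise affine on the tree, and the locally finite sums of point masses at points of type 2 or 3. Every such point mass is, up to sign, the Laplacian of some $\min(v(t-a),s)$. Thus $H^i(A,\mathcal H)=0$ for $i>0$.

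A function harmonic near the disc is constant there, and one harmonic near the circle has the form $a+b\,v(t)$ there. Since $A$ is contractible, $R\Gamma(A,\mathcal M)$ is zero for the disc and is $\R\,d'v(t)$ for the circle. The proposition follows.
\end{proof}

\subsection{Representability}
Let $\mathbf{RigDA}(K)$ and $\mathbf{DA}(k)$ be the categories of \'etale motives with rational coefficients \cite{AGV}. Write $M(X)$ for the motive of $X$.

\begin{thm}\label{thm:represent}
There is a commutative ring object $\bE$ in $\mathbf{RigDA}(K)$ with natural multiplicative isomorphisms
\[
\Hom(M(X),\bE(p)[p+q])\cong H^{p,q}(X)
\]
for all compact rig-smooth strictly $K$-analytic spaces $X$ and all $p,q\in\Z$.
\end{thm}

\begin{proof}
We follow the construction of \cite[\S2.1]{CD1}. On rig-smooth affinoids, let $E(p)$ be the presheaf of complexes $\cB^{p,\bullet}[-p]$. It is bounded below and satisfies \'etale descent, by Lemma~\ref{lem:descent}. It is $\mathbb D$-invariant by Proposition~\ref{prop:homotopy}.

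The Tate object $\Q(1)$ is the reduced presheaf of $(\mathbb U_0,1)$, shifted by $[-1]$. The closed form $d'v(t)$ defines a map $\Q(1)\to E(1)$. Since $\bigoplus E(p)$ is a graded commutative differential algebra, this map makes the $E(p)$, with trivial actions of the symmetric groups, into a commutative ring in symmetric $\Q(1)$-spectra. By Proposition~\ref{prop:homotopy}, the maps $E(p)\to R\underline{\Hom}(\Q(1),E(p+1))$ are quasi-isomorphisms, also for $p=-1$ with $E(-1)=0$. This proves the formula for affinoids. The general case follows from Lemma~\ref{lem:descent}(2).
\end{proof}

\section{Good Reduction}\label{sec:good}

Passage to the special fiber gives an equivalence from motives of smooth formal $K^\circ$-schemes to $\mathbf{DA}(k)$, both stably and effectively \cite[Theorem 3.1.10]{AGV}. So there is a monoidal functor $\xi\colon\mathbf{DA}(k)\to\mathbf{RigDA}(K)$ with $\xi M(U)=M(\fU_\eta)$ whenever $\fU$ is a smooth formal lift of $U$. Let $\chi$ be its right adjoint. For $U$ smooth over $k$, put
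\[
E_k(U)=\bigoplus_pR\Hom(M(U),\chi\bE(p)).
\]
If $\fU$ is an affine lift of $U$, then $E_k(U)\simeq\cB(\fU_\eta)$. We will compute $E_k$, including on varieties which do not lift.

\subsection{Forms on the special fiber}
Let $U$ be a variety over $k$. A family of elements $\gamma_z\in C(k(z))$, indexed by the points $z\in U$, has a value at each point of $U$ with coordinates in a valued field. We say that the family \emph{specializes} if the following holds. Let $(\Omega,\mu)$ be a valued field, let $z$ be a point of $U$ with values in its valuation ring, and let $\nu$ be a valuation on $\Omega_\mu$. Then the value at $z$ for the composite valuation equals the value at the reduction of $z$ for $\nu$.

Let $\cC(U)$ be the set of families $\gamma$ such that $\gamma$ and $d''\gamma$ specialize. This is a presheaf of differential algebras. An element that vanishes at the generic points vanishes everywhere.

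If $E$ is a $\Q$-Cartier divisor on a projective compactification of $U$, with support disjoint from $U$, then $d'E$ and $d'd''E$ lie in $\cC(U)$. There are also natural maps of differential algebras $C(Y,D)\to\cC(Y\setminus D)$. Indeed, on an alteration of the closure of $z$, Proposition~\ref{prop:gysin} and \eqref{eq:invariants} produce $\gamma_z\in C(k(z))$. The definition of values shows that this family specializes.

Let $\fU$ be a smooth affine formal scheme with special fiber $U$, and let $\gamma\in\cC(U)$. Each $x\in\fU_\eta$ gives a point $\Spec F_{\sH(x)}\to U$, and hence an element $\gamma_x\in C(F_{\sH(x)})\subset B_{\sH(x)}$.

\begin{lem}\label{lem:continuity}
The family $(\gamma_x)$ is a section of $\cB$ on $\fU_\eta$.
\end{lem}

\begin{proof}
Sections glue along finite closed covers. So we may assume that $U$ is closed in a torus, with coordinates lifted to units $f_1,\dots,f_a$ on $\fU$. Fix $x$. Add further units near $x$ to obtain a tuple $f$ with $t_f(x)=0$ and $\gamma_x=\alpha(\psi\circ t_f)_x$. Here $\psi$ is conewise linear, and $\alpha$ is a polynomial in the $d'x_j$ and $z_j$.

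The variety $W_x$, with coordinates $T$, maps to $U$. The elements $\gamma$ and $\alpha(\psi(\dv T))$ of $\cC(W_x)$ agree at the generic point, so they are equal.

Let $y$ be near $x$, put $u=t_f(y)$, and let $\nu$ be a valuation of $\mathbb F(\sH(y))$. By Lemma~\ref{lem:spread}, $W_x$ has a Hahn point with leading terms $\tilde f(y)\epsilon^u$. Evaluate the two equal elements at this point for $\nu^*$, and project $\R\times\Lambda_\nu$ to $\Lambda_\nu$. The second element gives the value of $\alpha(\psi\circ t_f)_y$ at $\nu$. Since $u_1=\dots=u_a=0$, the image of the Hahn point in $U$ is integral for $\ord$, and it reduces to the point defined by $y$. As $\gamma$ specializes, the first element gives the value of $\gamma_y$ at $\nu$. Hence $\gamma_y=\alpha(\psi\circ t_f)_y$.
\end{proof}

Let $\sigma_*$ denote restriction of presheaves along $\fU\mapsto U$. The lemma gives a multiplicative map $\sigma_*\cC\to\sigma_*E_k$. The functor $\sigma_*$ commutes with colimits and with Suslin's singular complex. It commutes with \'etale sheafification, because $\fU$ and $U$ have the same \'etale site. So it commutes with the motivic localization $\mathrm L$, and our map factors through $\sigma_*\mathrm L\cC$. On local objects $\sigma_*$ is the equivalence recalled above. We obtain a multiplicative map $\cC\to\mathrm L\cC\to E_k$ of presheaves on smooth $k$-varieties, and hence natural maps
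\[
\theta\colon C(Y,D)\longrightarrow E_k(Y\setminus D).
\]
Let $Q(Y,D)$ be the cone of $\theta$.

\subsection{Removing a divisor}

\begin{lem}\label{lem:remove}
Let $D=D'+Z$. If $Q(Z,D'|_Z)$ is acyclic, then $Q(Y,D')\to Q(Y,D)$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
By \eqref{eq:residue}, we must show that the map
\begin{equation}\label{eq:cones}
C(Z,D'|_Z)\,e_Z\longrightarrow\operatorname{cone}\bigl(E_k(Y\setminus D')\to E_k(Y\setminus D)\bigr)
\end{equation}
is a quasi-isomorphism. We deform to the normal cone. Let $\mathcal Y$ be the blow-up of $Y\times\PP^1$ along $Z\times0$, with exceptional divisor $P$. Let $\mathcal Z$ be the strict transform of $Z\times\PP^1$. Let $\mathcal D'$ be the sum of the strict transforms of $D'\times\PP^1$, $Y\times0$ and $Y\times\infty$.

The inclusions of $Y\times1$ and of $P$ in $\mathcal Y$ induce quasi-isomorphisms on the source of \eqref{eq:cones}, by \eqref{eq:line}. They do so on the target by homotopy purity \cite[\S3, Theorem 2.23]{MV}. We may therefore replace $Y$ by $P$. Then $Y\setminus D'$ is a line bundle over $Z^\circ=Z\setminus D'$, with zero section $Z^\circ$.

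Now \eqref{eq:cones} is the map $\theta$ for $(Z,D'|_Z)$, followed by multiplication by the class of $e_Z$. It remains to show that this multiplication identifies $E_k(Z^\circ)$ with the cone. This is Zariski local on $Z^\circ$. Over an affine open $V$ with fiber coordinate $t$, the divisor $Z-\dv t$ does not meet $V\times\A^1$. So $e_Z-d'\dv t$ lies in $\cC(V\times\A^1)$, and $e_Z$ has the same class in the cone as $d'\dv t$. On a lift of $V$ this form is $d'v(t)$, and Proposition~\ref{prop:homotopy} applies.
\end{proof}

\subsection{Computation of the cohomology}
Chow motives embed in $\mathbf{DA}(k)$ \cite{CD2}. So for $Y$ smooth and projective, the unit of $\chi\bE$ gives a cycle class map $\cl\colon CH^*(Y)_\R\to H^*(E_k(Y))$, compatible with correspondences.

\begin{thm}\label{thm:purity}
For every pair $(Y,D)$, the map $\theta\colon C(Y,D)\to E_k(Y\setminus D)$ is a quasi-isomorphism. Moreover, $\cl$ induces an isomorphism $N(Y)\cong H^*(E_k(Y))$.
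\end{thm}

\begin{proof}
For a point we have $E_k=B_K=\R$. Let $n\ge1$ and assume the theorem in dimension less than $n$. By Lemma~\ref{lem:remove}, for every pair of dimension at most $n$,
\begin{equation}\label{eq:Q}
Q(Y,\emptyset)\longrightarrow Q(Y,D)\quad\text{is a quasi-isomorphism.}
\end{equation}

First we compare $\theta$ with $\cl$. The complex $Q(\PP^1,\infty)$ is acyclic, by \eqref{eq:line} and homotopy invariance. Hence so is $Q(\PP^1,\emptyset)$. The projective bundle formula then gives $\theta(c_1(\mathcal O(1)))=\lambda\cl(c_1(\mathcal O(1)))$ on all projective spaces, for a single $\lambda\ne0$. Both maps are natural ring homomorphisms. By the splitting principle, $\theta=\lambda^p\cl$ on all Chern classes of degree $p$, and so on $CH^p(Y)_\R$. In particular $\cl$ factors through $N(Y)$. It is injective on $N(Y)$, since intersection numbers can be recovered by multiplying classes and pushing forward to a point.

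Next let $Y$ be connected of dimension $n$, and let $a\in H^*(E_k(Y))$. We show that $a$ is a cycle class. Choose a dense affine open $U$ and a smooth lift $\fU$. The generic fibers of the dense open subschemes of $\fU$ intersect in a single point $\zeta$. The field $\sH(\zeta)$ has value group $\Gamma$ and residue field $k(Y)$. By compactness and Propositions~\ref{prop:sheaf} and~\ref{prop:stalk},
\[
\varinjlim_{U'\subset U}E_k(U')\simeq B_{\sH(\zeta)}\simeq C(k(Y)).
\]
So on some dense open $U'$, the class $a$ is the image of a cocycle $\gamma\in\cC(U')$ that is a polynomial in forms $d'E_j$ and $d'd''E_j$.

Choose an alteration $f\colon Y'\to Y$ and a pair $(Y',D')$ such that $D'$ contains $f^{-1}(Y\setminus U')$ and supports the $E_j$. Then $f^*\gamma\in C(Y',D')$, so $f^*a$ maps to zero in the cohomology of $Q(Y',D')$. By \eqref{eq:Q} it maps to zero in that of $Q(Y',\emptyset)$. Thus $f^*a$ is a cycle class. Then so is $a=(\deg f)^{-1}f_*f^*a$.

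This shows that $Q(Y,\emptyset)$ is acyclic. By \eqref{eq:Q}, so is $Q(Y,D)$.
\end{proof}

Theorem B follows, since in its situation $M(X)=\xi M(Y)$.

\section{Dolbeault Cohomology and Poincar\'e Duality}\label{sec:duality}

\subsection{Finiteness and duality}
We use the following results of Ayoub, Gallauer and Vezzani \cite{AGV}.
\begin{enumerate}
\item[(a)] The category $\mathbf{RigDA}(K)$ is compactly generated, and the motive of a quasi-compact separated rig-smooth space is compact (Proposition 2.4.22).
\item[(b)] As $K$ is algebraically closed, this category is generated under colimits, shifts and twists by the motives $M(\fU_\eta)$ with $\fU$ smooth over $K^\circ$ (Proposition 3.7.17; see also \cite[2.5.34]{Ayo}).
\item[(c)] If $f\colon X\to\operatorname{Sp}K$ is smooth and proper, then $f_*\mathbf 1$ is the strong dual of $M(X)$. Moreover $f_!=f_*$, the projection formula holds, and $f^!\mathbf 1$ is the Thom object of the cotangent bundle (Corollary 4.1.8, Theorem 4.4.29).
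\end{enumerate}
By alterations, $\mathbf{DA}(k)$ is generated by Chow motives. So (a) and (b) imply that the compact objects of $\mathbf{RigDA}(K)$ form the thick subcategory generated by the $\xi M$, with $M$ a Chow motive over $k$. In particular they are dualizable. For a compact object $M$ put
\[
H(M)=\bigoplus_{p,i}\Hom(\mathbf 1,\bE\otimes M(p)[i]).
\]

\begin{prop}\label{prop:motivicduality}
The space $H(M)$ is finite dimensional, and evaluation induces a perfect pairing $H(M)\times H(M^\vee)\to H(\mathbf 1)=\R$.
\end{prop}

\begin{proof}
The pairing gives a natural transformation $H(M)\to H(M^\vee)^*$ of homological functors, compatible with boundary maps up to sign. By the five lemma, the objects satisfying the proposition form a thick subcategory. It is stable under Tate twists. For $M=\xi M(Y)^\vee$, with $Y$ smooth and projective, Theorem~\ref{thm:purity} identifies both spaces with $N(Y)$ and the pairing with the intersection pairing. This is perfect by the definition of numerical equivalence. These objects and their twists generate the compact objects.
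\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition~\ref{prop:delta}, the groups $H^{p,q}(X)$ of the introduction are those of Theorem~\ref{thm:represent}. Their sum is $H(M(X)^\vee)$, so they are finite dimensional. For duality we may assume $X$ connected.

Put $T=f^!\mathbf 1$. By (c), the dual of $f_*\mathbf 1$ is $f_*T$, and the evaluation map is the product followed by the counit:
\[
f_*\mathbf 1\otimes f_*T\longrightarrow f_*T\longrightarrow\mathbf 1 .
\]

We claim that $f^*\bE\otimes T\cong f^*\bE(n)[2n]$ as $f^*\bE$-modules. A local trivialization of the cotangent bundle gives a local generator. Two such generators differ by the pull-back of an element of $H^{0,0}(\mathrm{GL}_n^{\mathrm{an}})=\R$, and this element equals $1$ at the identity. So the generators agree on overlaps. They glue because $E(0)$ has no cohomology in negative degrees. This proves the claim.

Thus $H(f_*T)$ is a free module of rank one over $H(f_*\mathbf 1)=\bigoplus H^{p,q}(X)$, and the counit gives a linear form $\operatorname{tr}\colon H^{n,n}(X)\to\R$. By Proposition~\ref{prop:motivicduality}, the pairings $(\alpha,\beta)\mapsto\operatorname{tr}(\alpha\wedge\beta)$ are perfect. Since $H^{0,0}(X)=\R$, the space $H^{n,n}(X)$ has dimension one.

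By Stokes' formula, $\int_X$ is also a linear form on $H^{n,n}(X)$. It is nonzero, because a smooth bump form on a tropical chart has nonzero integral. Hence $\int_X$ is a nonzero multiple of $\operatorname{tr}$.
\end{proof}

In particular, if $X$ is connected, a rational $\delta$-form of type $(n,n)$ is $d''$-exact exactly when its integral is zero. The finiteness argument also applies to all compact rig-smooth strictly analytic spaces, with the sheaf of Section~\ref{sec:spaces}.

\subsection{Curves, tori, and general ground fields}

\begin{cor}\label{cor:curves}
For a smooth proper curve, the inclusion of the weakly smooth forms in $\cB$ induces isomorphisms on Dolbeault cohomology.
\end{cor}

\begin{proof}
The map respects products and integrals, so it is injective by Poincar\'e duality for weakly smooth forms \cite{GJR2}. For $p=0$ both theories compute $H^q(X,\R)$. For $p=1$ the dimensions then agree by the two duality theorems.
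\end{proof}

\begin{cor}\label{cor:tori}
Let $X=\Gm^{n,\mathrm{an}}/\Pi$, where $\Pi\subset(K^\times)^n$ maps isomorphically onto a lattice in $\R^n$. Then $H^{p,q}(X)=\bigwedge^p\R^n\otimes\bigwedge^q\R^n$.
\end{cor}

\begin{proof}
The fibers of $\trop\colon X\to\R^n/\Pi$ are products of circles. By Proposition~\ref{prop:homotopy}, $\cA^{p,\bullet}\to\trop_*\cB^{p,\bullet}$ is a quasi-isomorphism of complexes of soft sheaves. The Lagerberg cohomology of $\R^n/\Pi$ is given by the constant forms.
\end{proof}

Finally, let $K_0$ be any complete nontrivially valued non-Archimedean field, and let $K$ be its completed algebraic closure. For $X$ smooth over $K_0$, define the rational $\delta$-forms on $X$ to be the Galois invariant ones on $X_K$.

\begin{cor}\label{cor:anyfield}
Theorem A holds for smooth proper spaces over $K_0$.
\end{cor}

\begin{proof}
A form on $X_K$ has finitely many local presentations, which can be chosen over a finite extension of $K_0$. So the Galois group $G$ acts on forms with open stabilizers, and $H^{p,q}(X)=H^{p,q}(X_K)^G$. The action on the finite dimensional space $H^{p,q}(X_K)$ factors through a finite quotient and preserves the integration pairing. By averaging, the pairing remains perfect on invariants.
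\end{proof}

\begin{thebibliography}{GJR2}

\bibitem[AGV]{AGV} J.~Ayoub, M.~Gallauer, A.~Vezzani, \emph{The six-functor formalism for rigid analytic motives}, Forum Math. Sigma 10 (2022).

\bibitem[Ayo]{Ayo} J.~Ayoub, \emph{Motifs des vari\'et\'es analytiques rigides}, M\'em. Soc. Math. Fr. 140--141 (2015).

\bibitem[Ber]{Ber} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem[BGS]{BGS} S.~Bloch, H.~Gillet, C.~Soul\'e, \emph{Non-Archimedean Arakelov theory}, J. Algebraic Geom. 4 (1995).

\bibitem[Bre]{Bre} G.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[CD1]{CD1} D.-C.~Cisinski, F.~D\'eglise, \emph{Mixed Weil cohomologies}, Adv. Math. 230 (2012).

\bibitem[CD2]{CD2} D.-C.~Cisinski, F.~D\'eglise, \emph{Triangulated categories of mixed motives}, Springer, 2019.

\bibitem[CLD]{CLD} A.~Chambert-Loir, A.~Ducros, \emph{Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich}, arXiv:1204.6277v1.

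\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[FS]{FS} W.~Fulton, B.~Sturmfels, \emph{Intersection theory on toric varieties}, Topology 36 (1997).

\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GJR1]{GJR1} W.~Gubler, P.~Jell, J.~Rabinoff, \emph{Forms on Berkovich spaces based on harmonic tropicalizations}, arXiv:2111.05741.

\bibitem[GJR2]{GJR2} W.~Gubler, P.~Jell, J.~Rabinoff, \emph{Dolbeault cohomology of graphs and Berkovich curves}, arXiv:2111.05747.

\bibitem[GK]{GK} W.~Gubler, K.~K\"unnemann, \emph{A tropical approach to nonarchimedean Arakelov geometry}, Algebra Number Theory 11 (2017).

\bibitem[GN]{GN} F.~Guill\'en, V.~Navarro Aznar, \emph{Un crit\`ere d'extension des foncteurs d\'efinis sur les sch\'emas lisses}, Publ. Math. IH\'ES 95 (2002).

\bibitem[Gow]{Gow} R.~Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. 357 (2005).

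\bibitem[GS]{GS} H.~Gillet, C.~Soul\'e, \emph{Descent, motives and $K$-theory}, J. Reine Angew. Math. 478 (1996).

\bibitem[Gub]{Gub} W.~Gubler, \emph{Forms and currents on the analytification of an algebraic variety}, in: Nonarchimedean and tropical geometry, Springer, 2016.

\bibitem[Jel]{Jel} P.~Jell, \emph{Tropical Hodge numbers of non-archimedean curves}, Israel J. Math. 229 (2019).

\bibitem[JSS]{JSS} P.~Jell, K.~Shaw, J.~Smacka, \emph{Superforms, tropical cohomology, and Poincar\'e duality}, Adv. Geom. 19 (2019).

\bibitem[JW]{JW} P.~Jell, V.~Wanner, \emph{Poincar\'e duality for the tropical Dolbeault cohomology of non-archimedean Mumford curves}, J. Number Theory 187 (2018).

\bibitem[Kat]{Kat} E.~Katz, \emph{Tropical intersection theory from toric varieties}, Collect. Math. 63 (2012).

\bibitem[Lag]{Lag} A.~Lagerberg, \emph{Super currents and tropical geometry}, Math. Z. 270 (2012).

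\bibitem[Mih1]{Mih1} A.~Mihatsch, \emph{On tropical intersection theory}, Selecta Math. 29 (2023); arXiv:2107.12067.

\bibitem[Mih2]{Mih2} A.~Mihatsch, \emph{$\delta$-forms on Lubin--Tate spaces}, Duke Math. J. 173 (2024); arXiv:2112.10018.

\bibitem[Mik]{Mik} R.~Mikami, \emph{Tropical intersection homology}, arXiv:2412.20748.

\bibitem[Mor]{Mor} J.~Morgan, \emph{The algebraic topology of smooth algebraic varieties}, Publ. Math. IH\'ES 48 (1978).

\bibitem[MS]{MS} D.~Maclagan, B.~Sturmfels, \emph{Introduction to tropical geometry}, Amer. Math. Soc., 2015.

\bibitem[MV]{MV} F.~Morel, V.~Voevodsky, \emph{$\mathbb A^1$-homotopy theory of schemes}, Publ. Math. IH\'ES 90 (1999).

\bibitem[Sch]{Sch} P.~Scholze, \emph{Berkovich motives}, arXiv:2412.03382.

\bibitem[Thu]{Thu} A.~Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Rennes, 2005.

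\bibitem[Vez]{Vez} A.~Vezzani, \emph{The Berkovich realization for rigid analytic motives}, J. Algebra 527 (2019).

\end{thebibliography}

\end{document}
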